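\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\dbar}{\overline{\partial}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Holomorphic Half-Forms and the Signature of Compact Quotients of Bounded Domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A compact quotient of the bidisc has signature zero, and a compact quotient of the ball in $\C^2$ has positive signature.
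We prove that a compact complex surface $X=\Gamma\backslash\Omega$ has nonnegative signature for every bounded domain $\Omega\subset\C^2$, with no assumption on the topology or the boundary of $\Omega$.
This gives the optimal bounds for the Chern numbers of such surfaces:
\begin{center}
$2c_2(X)\leq c_1^2(X)\leq 3c_2(X)$.
\end{center}
The proof identifies the signature with eight times a von Neumann dimension, by showing that square-integrable holomorphic half-forms vanish.
We then consider an aspherical compact complex surface with word-hyperbolic fundamental group.
In the K\"ahler case we show that the square-integrable holomorphic forms of weight $\frac12+\eps$ on its universal cover have von Neumann dimension $o(\eps^2)$.
We deduce that every such surface, K\"ahler or not, satisfies
\begin{center}
$c_1^2(X)>2c_2(X)$.
\end{center}
\end{abstract}

\tableofcontents

\section{Introduction}

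A compact quotient of a bounded domain is a compact complex manifold $X=\Gamma\backslash\Omega$, where $\Omega\subset\C^n$ is bounded, open and connected, and $\Gamma$ is a group of biholomorphisms acting freely and properly discontinuously.
Its canonical bundle $K_X$ is ample.
For $n=1$ these manifolds are exactly the curves of genus at least two, so they are recognized by their Chern number.
For $n=2$ it is a basic problem of uniformization theory to find which surfaces arise in this way, see \cite{Kol,Wo}.
The first invariants to consider are the Chern numbers $c_1^2=K_X^2$ and $c_2$.
They determine the holomorphic Euler characteristic and the signature:
\[
\chi=\chi(\mathcal{O}_X)=\tfrac{1}{12}(c_1^2+c_2),\qquad
\sigma(X)=\tfrac13(c_1^2-2c_2)=K_X^2-8\chi .
\]
Y.~Miyaoka and S.-T.~Yau proved $c_1^2\leq 3c_2$ \cite{Mi,Yau}, which is the optimal upper bound.
We are concerned with the optimal lower bound.

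The classical examples come from the two bounded symmetric domains in $\C^2$.
By Hirzebruch proportionality, $c_1^2=2c_2$ for the bidisc and $c_1^2=3c_2$ for the ball.
Kodaira fibrations give further examples by the simultaneous uniformization of L.~Bers \cite{Be}, and their signature is positive \cite{At69,Kod}.
Outside the symmetric case one cannot expect the domain to have a simple shape.
Indeed, a bounded domain with a compact quotient is biholomorphic to a symmetric one as soon as it is convex \cite{Fr} or semialgebraic \cite{OAI}.

All these examples are aspherical, that is, their universal covers are contractible.
F.~Zheng proved $c_1^2\geq 2c_2$ for surfaces that carry a K\"ahler metric of nonpositive sectional curvature, by a study of the first Pontrjagin form \cite{Zh}.
Without a curvature assumption, the best bound we know of is the following one, which improves an inequality of F.~Johnson and D.~Kotschick \cite{JK}.

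\begin{theorem}[M.~Albanese, L.~Di~Cerbo and L.~Lombardi \cite{ADL}]
An aspherical surface of general type satisfies $c_2\geq\frac95|\sigma|$. In particular $K_X^2\geq 3\chi$.
\end{theorem}

The same authors point out that it is unknown whether such a surface can have negative signature \cite[Section 2]{ADL}.

In Section \ref{sdomain} we determine the optimal lower bound for quotients of bounded domains.
The domain need not be contractible, or even simply connected.

\begin{theorem}[Main Theorem I]\label{tmain1}
Let $X$ be a compact quotient of a bounded domain in $\C^2$.
Then $\sigma(X)\geq 0$. Hence
\begin{center}
$8\chi\leq K_X^2\leq 9\chi$,
\end{center}
and both bounds are attained.
\end{theorem}

The proof uses half-forms, which are sections of a square root of the canonical bundle on a Galois cover of $X$.
The $L^2$-index of this square root is $-\sigma(X)/8$.
Thus a negative signature forces the existence of square-integrable holomorphic half-forms.
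The product of two of them is an integrable holomorphic $2$-form.
We show that an integrable holomorphic $2$-form on $\Omega$ stays holomorphic when it is extended by zero to $\C^2$, and so it vanishes.

In Sections \ref{sprim} and \ref{shyp} we replace the embedding into $\C^2$ by a topological hypothesis, and we obtain a strict inequality.

\begin{theorem}[Main Theorem II]\label{tmain2}
Let $X$ be an aspherical compact complex surface whose fundamental group is word-hyperbolic.
Then $X$ is of general type and
\begin{center}
$\sigma(X)>0$.
\end{center}
\end{theorem}

\begin{corollary}\label{cneg}
A closed oriented aspherical $4$-manifold with word-hyperbolic fundamental group and signature zero is not homotopy equivalent to a compact complex surface.
This applies to every negatively curved closed oriented Riemannian $4$-manifold of signature zero.
\end{corollary}

The vanishing of half-forms says nothing about the case $\sigma=0$.
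To exclude this case we vary the weight.
If $\sigma=0$, the $L^2$-index of $K^{1/2+\eps}$ is $\eps^2K_X^2/2$, exactly as for a product of two curves.
We prove that hyperbolicity forces the von Neumann dimension of the space of holomorphic sections to be $o(\eps^2)$.
This is done by estimating the Toeplitz operator whose symbol is the Bergman function of the same space.

Several ingredients are due to others.
M.~Gromov \cite{Gr} introduced the twist by a small multiple of a bounded $1$-form in the $L^2$-index theorem on K\"ahler hyperbolic manifolds.
Multiplying square-integrable sections to obtain integrable ones is a standard step in the construction of Poincar\'e series \cite{Gr,Kol}.
Lemma \ref{ltoep} rests on the trace formula for Toeplitz operators with invariant symbols, given for holomorphic discrete series by F.~R\u{a}dulescu \cite{Ra} and J.~Yang \cite{Ya}.

The two main theorems answer the question of \cite{ADL} for quotients of bounded domains and for hyperbolic fundamental groups.
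We do not settle it for an arbitrary aspherical surface.

Section \ref{sdim} collects the facts on von Neumann dimensions that we need.
Main Theorem I is proved in Section \ref{sdomain}.
Section \ref{sprim} constructs primitives of closed $2$-forms on a Gromov hyperbolic universal cover.
They are used in Section \ref{shyp} to prove Main Theorem II.

\section{Square-Integrable Sections and Von Neumann Dimensions}\label{sdim}

In this section $X$ is a compact connected complex surface with a Hermitian metric, and $Y\to X$ is a connected Galois cover with group $G$.
Our notation is as follows.
\begin{itemize}
\item $\mu$ is the volume measure of the lifted metric on $Y$, and $\F\subset Y$ is a relatively compact measurable fundamental domain.
\item $D(y,r)$ is the ball of radius $r$ about $y\in Y$.
\item $K$ is the canonical bundle of $Y$. Its metric is normalized by $\omega\wedge\overline{\omega}=|\omega|^2d\mu$.
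\item $\|\cdot\|$ is the $L^2$-norm and $\|\cdot\|_\infty$ is the supremum norm.
\end{itemize}
Since $Y$ is complete, there are functions $\varphi_k\in C_c^\infty(Y)$ with
\begin{equation}\label{ecut}
0\leq\varphi_k\leq 1,\qquad \varphi_k\to 1\ \text{pointwise},\qquad |d\varphi_k|\leq 1/k .
\end{equation}
Applying Stokes' theorem to $\varphi_k\xi$ gives Gaffney's formula \cite{Ga}: if $\xi$ is a smooth $3$-form such that $\xi$ and $d\xi$ are integrable, then $\int_Yd\xi=0$.

\subsection{The Bergman function and a Toeplitz operator}

\begin{definition}
A holomorphic Hermitian line bundle $L$ on $Y$ is \emph{projectively invariant} if every element of $G$ lifts to a holomorphic isometry of $L$.
\end{definition}

Fix such a bundle, and let $H(L)$ be the Hilbert space of its square-integrable holomorphic sections.
The mean value inequality on $\overline{\F}$, transported by $G$, gives a constant $C_L$ with
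\begin{equation}\label{emean}
|u(y)|^2\leq C_L\int_{D(y,1)}|u|^2d\mu,\qquad u\in H(L),\ y\in Y .
\end{equation}
So every $u\in H(L)$ is bounded, and $H(L)$ has a reproducing kernel $P(x,y)$.
The function $|P(x,y)|$ is symmetric and invariant under the diagonal action of $G$.
If $(u_j)$ is an orthonormal basis of $H(L)$, the \emph{Bergman function}
\[
B(x)=\sum_j|u_j(x)|^2=\int_Y|P(x,y)|^2d\mu(y)
\]
is bounded and $G$-invariant.
The \emph{von Neumann dimension} of $H(L)$ is
\[
d(L)=\int_{\F}B\,d\mu .
\]
It is zero if and only if $H(L)=0$.

The next lemma bounds $d(L)$ by the norm of the Toeplitz operator on $H(L)$ with symbol $B$.
The exchange of fundamental domains in its proof is the one used for the trace formulas in \cite[Section 3]{Ya}.

\begin{lemma}\label{ltoep}
Let $\lambda\geq0$, and suppose $\int_YB|u|^2d\mu\leq\lambda\|u\|^2$ for all $u\in H(L)$.
Then $d(L)\leq\lambda\,\mu(\F)$.
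\end{lemma}

\begin{proof}
For each $x\in Y$ there is a section $k_x\in H(L)$ with $|k_x(y)|=|P(x,y)|$ and $\|k_x\|^2=B(x)$.
We apply the hypothesis to $k_x$ and integrate over $x\in\F$:
\[
\lambda\, d(L)\geq\int_{\F}\int_YB(y)|P(x,y)|^2d\mu(y)\,d\mu(x).
\]
The integrand is invariant under the diagonal action of $G$.
Both $\F\times Y$ and $Y\times\F$ are fundamental domains for this action.
Hence the right side equals
\[
\int_{\F}B(y)\int_Y|P(x,y)|^2d\mu(x)\,d\mu(y)=\int_{\F}B^2d\mu\geq\frac{d(L)^2}{\mu(\F)},
\]
where the last step is the Cauchy--Schwarz inequality.
\end{proof}

\subsection{The $L^2$-index and the signature}

Let $h^q(L)$ be the von Neumann dimension of the space of square-integrable $\dbar$-harmonic $(0,q)$-forms with values in $L$.
It is defined from an orthonormal basis in the same way as $d(L)$, so it is nonnegative.
We have $h^0(L)=d(L)$.
The Hodge star identifies the harmonic $(0,2)$-forms with $H(K\otimes L^{-1})$, so $h^2(L)=d(K\otimes L^{-1})$.

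The Chern form $c_1(L)$ is $G$-invariant and descends to $X$.
The lifts of the elements of $G$ form a central extension of $G$ by the circle.
We need the version of Atiyah's theorem for such an extension.

\begin{theorem}[{\cite{At76}, \cite[Section 2.3]{Gr}, \cite{Wa}}]\label{tindex}
If $L$ is projectively invariant, the numbers $h^q(L)$ are finite and
\[
h^0(L)-h^1(L)+h^2(L)=\chi(\mathcal{O}_X)+\frac12\int_Xc_1(L)\wedge\bigl(c_1(L)-c_1(K)\bigr).
\]
\end{theorem}

The $L^2$-index depends only on the principal symbol, so the metric need not be K\"ahler.

\begin{corollary}\label{cindex}
Let $L$ be projectively invariant, and suppose $c_1(L)=(\frac12+\eps)\,c_1(K)$ as forms, where $\eps\in\R$.
Then
\[
d(L)+d(K\otimes L^{-1})-h^1(L)=-\frac{\sigma(X)}{8}+\frac{\eps^2}{2}K_X^2 .
\]
\end{corollary}

\begin{proof}
The right side in Theorem \ref{tindex} is $\chi+\frac12(\eps^2-\frac14)K_X^2$, and $\sigma(X)=K_X^2-8\chi$.
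\end{proof}

\section{Compact Quotients of Bounded Domains}\label{sdomain}

Throughout this section $X=\Gamma\backslash\Omega$ is a compact quotient of a bounded domain $\Omega\subset\C^2$.
We give $\Omega$ the metric lifted from a Hermitian metric on $X$.
Euclidean norms are denoted by $|\cdot|_E$ and Lebesgue measure by $dV$.
We write $dz=dz_1\wedge dz_2$.

\subsection{Integrable holomorphic $2$-forms}

Let $\lambda_1(z)\geq\lambda_2(z)>0$ be the eigenvalues of the lifted Hermitian metric with respect to the Euclidean one at $z\in\Omega$.

\begin{lemma}\label{leig}
There is a constant $c>0$ such that $\lambda_2\geq c$ on $\Omega$.
\end{lemma}

\begin{proof}
Choose a compact set $S\subset\Omega$ with $\Gamma S=\Omega$.
The elements of $\Gamma$ are uniformly bounded holomorphic maps $\Omega\to\C^2$.
By the Cauchy estimates their derivatives are uniformly bounded on $S$.
The two metrics are comparable on $S$.
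So there is a constant $C$ such that
\[
|d\gamma(v)|_E\leq C|v|=C|d\gamma(v)|
\]
for all $\gamma\in\Gamma$ and all tangent vectors $v$ at points of $S$.
Every tangent vector of $\Omega$ has the form $d\gamma(v)$, so we may take $c=C^{-2}$.
\end{proof}

\begin{proposition}\label{pL1}
Let $\omega$ be a holomorphic $2$-form on $\Omega$ with $\int_\Omega|\omega|\,d\mu<\infty$.
Then $\omega=0$.
\end{proposition}

\begin{proof}
Write $\omega=F\,dz$.
We have $d\mu=\lambda_1\lambda_2\,dV$ and $|dz|=2(\lambda_1\lambda_2)^{-1/2}$.
So the hypothesis says that
\[
M=\int_\Omega|F|\sqrt{\lambda_1\lambda_2}\,dV<\infty .
\]
By Lemma \ref{leig}, $F$ is integrable for $dV$.
Let $\widetilde F\in L^1(\C^2)$ be its extension by zero.

Take $\varphi_k\in C_c^\infty(\Omega)$ as in \eqref{ecut}.
The functions $\varphi_kF$ belong to $C_c^\infty(\C^2)$ and converge to $\widetilde F$ in $L^1(\C^2)$.
Using Lemma \ref{leig} again, we get
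\[
|d\varphi_k|_E\leq\sqrt{\lambda_1}\,|d\varphi_k|\leq\frac{\sqrt{\lambda_1\lambda_2}}{k\sqrt c}.
\]
Therefore
\[
\int_{\C^2}|\dbar(\varphi_kF)|_E\,dV\leq\int_\Omega|F|\,|d\varphi_k|_E\,dV\leq\frac{M}{k\sqrt c}\longrightarrow 0 .
\]
Thus $\dbar\widetilde F=0$ on $\C^2$ in the sense of distributions, and $\widetilde F$ agrees almost everywhere with an entire function.
This function vanishes outside a bounded set, so it is zero.
\end{proof}

\subsection{Half-forms and the proof of Main Theorem I}

If $\Omega$ is not simply connected, the Jacobian of an element of $\Gamma$ may have no square root.
We therefore pass to a cover.
Put $A=H_1(\Omega;\Z/2)$, and let $\pi\colon Y\to\Omega$ be the cover associated with the kernel of $\pi_1(\Omega)\to A$.
Its deck group is $A$.
The kernel is characteristic in $\pi_1(\Omega)$, which is normal in $\pi_1(X)$.
Hence $Y\to X$ is Galois, and its group $G$ is an extension of $\Gamma$ by $A$.

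Let $L$ be the trivial holomorphic line bundle on $Y$, with the metric for which a function $f$ has squared pointwise norm $|f|^2\,|\pi^*dz|$.
The map $f_1\otimes f_2\mapsto f_1f_2\,\pi^*dz$ is a holomorphic isometry $L\otimes L\cong K$.

\begin{lemma}\label{lroot}
The bundle $L$ is projectively invariant.
\end{lemma}

\begin{proof}
Let $\tilde\gamma\in G$ lie over $\gamma\in\Gamma$, and let $J\colon\Omega\to\C^\times$ be the Jacobian of $\gamma$.
The winding number of $J$ modulo $2$ is a homomorphism $\pi_1(\Omega)\to\Z/2$, so it vanishes on $\pi_1(Y)$.
Hence $J\circ\pi=j^2$ for a holomorphic function $j$ on $Y$.
The identity $\tilde\gamma^*\pi^*dz=j^2\,\pi^*dz$ gives $|\pi^*dz|\circ\tilde\gamma=|j|^2\,|\pi^*dz|$.
So $(y,v)\mapsto(\tilde\gamma y,\,v/j(y))$ is a holomorphic isometry of $L$ over $\tilde\gamma$.
\end{proof}

\begin{proposition}\label{phalf}
We have $H(L)=0$.
\end{proposition}

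\begin{proof}
Let $f\in H(L)$ and $a\in A$.
Since $a$ preserves $\pi^*dz$, the function $f\circ a$ also lies in $H(L)$.
By the Cauchy--Schwarz inequality, the holomorphic $2$-form $f\cdot(f\circ a)\,\pi^*dz$ is integrable on $Y$.
It follows that the series
\[
F_a(z)=\sum_{\pi(y)=z}f(y)f(ay)
\]
converges in $L^1$ on small balls in $\Omega$, and hence locally uniformly.
The form $F_a\,dz$ is holomorphic and integrable on $\Omega$.
By Proposition \ref{pL1}, $F_a=0$.

Now fix $y\in Y$ and set $\phi(b)=f(by)$ for $b\in A$.
The mean value inequality on the disjoint translates of a small ball about $y$ shows that $\phi\in\ell^2(A)$.
Every element of $A$ is its own inverse, so
\[
(\phi*\phi)(a)=\sum_{b\in A}\phi(b)\phi(ab)=F_a(\pi(y))=0,\qquad a\in A .
\]
Let $\widehat\phi\in L^2(\widehat A)$ be the Fourier transform of $\phi$ on the compact dual group.
We have just shown that all Fourier coefficients of $\widehat\phi^{\,2}\in L^1(\widehat A)$ vanish.
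Thus $\widehat\phi=0$, and in particular $f(y)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tmain1}]
By Lemma \ref{lroot} we may apply Corollary \ref{cindex} to $L$ with $\eps=0$.
As $K\otimes L^{-1}\cong L$, Proposition \ref{phalf} gives
\[
\sigma(X)=8\,h^1(L)\geq 0 .
\]
This is the inequality $K_X^2\geq8\chi$.
Since $K_X$ is ample, $K_X^2\leq 9\chi$ by \cite{Mi,Yau}.
Products of two curves of genus at least two attain the lower bound, and compact ball quotients attain the upper bound.
\end{proof}

\begin{example}\label{ebidisc}
Let $X$ be a product of curves of genera $g_1,g_2\geq2$, so that $\Omega$ is the bidisc.
For $\eps>0$ the space $H(K^{1/2+\eps})$ is the weighted Bergman space with weight
\[
(1-|z_1|^2)^{2\eps-1}(1-|z_2|^2)^{2\eps-1}.
\]
It is a holomorphic discrete series representation of the universal cover of $SL(2,\R)^2$.
Its von Neumann dimension is $4\eps^2(g_1-1)(g_2-1)=\eps^2K_X^2/2$.
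So the exponent $\frac12$ in Proposition \ref{phalf} cannot be increased.
\end{example}

\section{Primitives of Closed Forms on Hyperbolic Covers}\label{sprim}

In this section $X$ is a closed aspherical Riemannian manifold, $\Gamma=\pi_1(X)$ is word-hyperbolic, and $Y$ is the universal cover.
It is well known that bounded closed $2$-forms on such a space have bounded primitives, compare \cite{Gr}.
We need a more precise statement: up to a small error, the value of the primitive at a point depends only on the form near that point.

\subsection{Comparison with real hyperbolic space}

We use the following theorem of M.~Bonk and O.~Schramm \cite[Theorem 1.1]{BS}.
A Gromov hyperbolic geodesic space with bounded growth at some scale is roughly similar, and in particular quasi-isometric, to a convex subset of a real hyperbolic space $\mathbb{H}^N$.
This applies to a Cayley graph of $\Gamma$.
After replacing the convex set by its open $1$-neighborhood, we obtain an open convex set $Z\subset\mathbb{H}^N$ and a quasi-isometry $f_0\colon\Gamma\to Z$.

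\begin{lemma}\label{lmaps}
There are smooth maps $f\colon Y\to Z$ and $g\colon Z\to Y$, and a smooth homotopy $h\colon[0,1]\times Y\to Y$ from $g\circ f$ to the identity, all with bounded first derivatives.
\end{lemma}

\begin{proof}
Let $p=(p_\gamma)_{\gamma\in\Gamma}$ be a smooth partition of unity on $Y$ formed by the translates of one compactly supported function.
Let $q=(q_\gamma)_{\gamma\in\Gamma}$ be the partition of unity on $Z$ obtained by normalizing radial bump functions of a fixed large radius about the points $f_0(\gamma)$.
Since $f_0$ is a quasi-isometry, these bump functions have bounded overlap and their sum is bounded below on $Z$.
So the derivatives $dq_\gamma$ are uniformly bounded.

In the hyperboloid model, define $f(y)$ to be the point of $\mathbb{H}^N$ on the ray through $\sum_\gamma p_\gamma(y)f_0(\gamma)$.
It lies in $Z$ by convexity.
On any unit ball in $Y$, only boundedly many points $f_0(\gamma)$ occur in this sum, and they are at bounded distance from each other.
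We may move them into a fixed compact set by an isometry of $\mathbb{H}^N$.
This shows that $df$ is bounded, and that $f(y)$ is at bounded distance from $f_0(\gamma)$ whenever $p_\gamma(y)\neq0$.

Let $\mathcal{R}$ be the Rips complex of probability vectors on $\Gamma$ whose support has diameter at most $m$.
We take $m$ so large that the following two conditions hold.
\begin{enumerate}[label=(\roman*)]
\item The map $q$ sends each unit ball of $Z$ into one simplex of $\mathcal{R}$.
\item The maps $p$ and $q\circ f$ send each unit ball of $Y$ into a common simplex of $\mathcal{R}$.
\end{enumerate}
The group $\Gamma$ is torsion-free because $X$ is aspherical.
So it acts freely on the set of simplices of $\mathcal{R}$, with finitely many orbits.
As $Y$ is contractible, induction over the skeleta gives an equivariant map $r\colon\mathcal{R}\to Y$ that is smooth on each closed simplex.
Its derivative in barycentric coordinates is uniformly bounded.

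Put $g=r\circ q$.
By (i), $g$ is smooth with bounded derivative.
By (ii), the same holds for the homotopy
\[
(t,y)\mapsto r\bigl((1-t)\,q(f(y))+t\,p(y)\bigr)
\]
from $g\circ f$ to $r\circ p$.
The map $r\circ p\colon Y\to Y$ is smooth and equivariant.
Since the action is free and $Y$ is contractible, there is a smooth equivariant homotopy from $r\circ p$ to the identity.
Its derivative is bounded because $X$ is compact.
We obtain $h$ by joining the two homotopies with a smooth change of the time parameter.
\end{proof}

\subsection{The local part and the remainder}

\begin{proposition}\label{pprim}
There is a real linear operator $T$, from bounded smooth closed $2$-forms on $Y$ to bounded smooth $1$-forms, such that $dT\beta=\beta$.
For each $R>0$ it is a sum $T=T_R'+T_R''$ of linear operators with values in measurable $1$-forms, which satisfy
\[
|T_R'\beta(y)|\leq C\sup_{D(y,\,C(1+R))}|\beta|,\qquad\quad |T_R''\beta(y)|\leq Ce^{-R}\|\beta\|_\infty
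\]
for every $y\in Y$.
The constant $C$ is independent of $R$, $y$ and $\beta$.
\end{proposition}

\begin{proof}
Fix $o\in Z$ and let $c(t,z)=\exp_o(t\exp_o^{-1}z)$ be the geodesic contraction of $Z$.
For a smooth closed $2$-form $\alpha$ on $Z$, the form
\[
Q\alpha=\int_0^1\iota_{\partial_t}c^*\alpha\,dt
\]
is a smooth primitive of $\alpha$.

Let $\ell$ be the distance from $o$ to $z$.
The vector $\partial_tc(t,z)$ is radial and has length $\ell$.
The derivative of $c(t,\cdot)$ sends radial vectors to radial vectors, and these contribute nothing to $Q\alpha$.
It multiplies the length of an orthogonal vector by
\[
\frac{\sinh(t\ell)}{\sinh\ell}\leq e^{-(1-t)\ell}.
\]
We use $s=(1-t)\ell$ as the variable of integration.
Then the integrand of $Q\alpha(z)$ has norm at most $e^{-s}|\alpha(z_s)|$, where $z_s$ is the point of the segment $[z,o]$ at distance $s$ from $z$.
Let $Q_R'\alpha$ and $Q_R''\alpha$ be the parts of the integral with $s\leq R$ and $s>R$.
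Then $|Q_R'\alpha(z)|$ is at most the supremum of $|\alpha|$ within distance $R$ of $z$, and $|Q_R''\alpha(z)|\leq e^{-R}\|\alpha\|_\infty$.

Take $f,g,h$ from Lemma \ref{lmaps} and set $S\beta=\int_0^1\iota_{\partial_t}h^*\beta\,dt$.
The homotopy formula gives $dS\beta=\beta-f^*g^*\beta$.
Define
\[
T=S+f^*Qg^*,\qquad T_R'=S+f^*Q_R'g^*,\qquad T_R''=f^*Q_R''g^* .
\]
Then $dT\beta=\beta$.
The paths $t\mapsto h(t,y)$ have bounded length.
In particular $g(f(y))$ is at bounded distance from $y$.
The map $g$ is Lipschitz since $Z$ is convex.
So $g$ sends the points within distance $R$ of $f(y)$ into $D(y,C(1+R))$.
Both estimates now follow from the bounds on $df$, $dg$ and $dh$.
\end{proof}

We extend these operators to complex forms by linearity.

\section{Aspherical Surfaces with Hyperbolic Fundamental Group}\label{shyp}

From now on $X$ is an aspherical compact complex surface with word-hyperbolic fundamental group $\Gamma$, and $Y$ is its universal cover.
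We fix a Hermitian metric on $X$, which we take to be K\"ahler if $X$ admits such a metric.
Let $\Pi$ be the orthogonal projection from the square-integrable $(2,0)$-forms on $Y$ onto $H(K)$.

\subsection{Two estimates for holomorphic $2$-forms}

\begin{lemma}\label{lsplit}
For every $\delta>0$ there are a constant $C_\delta$ and a decomposition $T=T'+T''$ into linear operators such that
\[
\|T'\overline\alpha\|\leq C_\delta\|\alpha\|,\qquad\quad\|T''\overline\alpha\|_\infty\leq\delta\|\alpha\|
\]
for all $\alpha\in H(K)$.
\end{lemma}

\begin{proof}
A holomorphic $2$-form on a surface is closed.
By \eqref{emean} we have $\|\alpha\|_\infty^2\leq C_K\|\alpha\|^2$.
So Proposition \ref{pprim} applies to $\overline\alpha$, and the second estimate holds for $T''=T_R''$ if $R$ is large.
Fix such an $R$ and put $R_1=C(1+R)+1$.
Using \eqref{emean} once more, we obtain
\[
|T_R'\overline\alpha(y)|^2\leq C^2C_K\int_{D(y,R_1)}|\alpha|^2d\mu .
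\]
The balls of radius $R_1$ have uniformly bounded volume.
Integration over $y$ gives the first estimate.
\end{proof}

\begin{lemma}\label{lgap}
Suppose $X$ is K\"ahler.
There is a constant $C_0$ such that
\[
\|\omega-\Pi\omega\|\leq C_0\|d\omega\|
\]
for every smooth $(2,0)$-form $\omega$ on $Y$ such that $\omega$ and $d\omega$ are square-integrable.
\end{lemma}

\begin{proof}
By Proposition \ref{pprim}, the K\"ahler form of $Y$ has a bounded primitive.
Gromov's theorem \cite[Theorem 1.4.A]{Gr} states that on a complete K\"ahler manifold with this property, the Hodge Laplacian $\Delta$ is bounded below by a positive constant on the orthogonal complement of the harmonic $L^2$-forms.
We have $\Delta=2\Delta_{\dbar}$.
On $(2,0)$-forms, $\dbar^*=0$ and $\dbar=d$, and the harmonic $L^2$-forms are the elements of $H(K)$.
By completeness, $\omega$ lies in the form domain of $\Delta_{\dbar}$.
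The lemma follows by applying the lower bound to $\omega-\Pi\omega$.
\end{proof}

\subsection{Real powers of the canonical bundle}

Since $Y$ is contractible, $K$ has a smooth section $\tau$ of norm one.
The Chern connection is given by $\nabla\tau=i\theta\otimes\tau$ for a real $1$-form $\theta$.
The form $d\theta$ is $\Gamma$-invariant and of type $(1,1)$.
As a $2$-form, $\tau$ satisfies $d\tau=i\theta\wedge\tau$.

For $t\in\R$, let $K^t$ be the trivial Hermitian line bundle with connection $d+it\theta$.
Its curvature has type $(1,1)$, so it is a holomorphic bundle.
Its holomorphic sections are the functions $u$ with
\begin{equation}\label{ehol}
\dbar u=-it\,\theta^{0,1}u .
\end{equation}
For $\gamma\in\Gamma$ we may write $\gamma^*\theta-\theta=d\psi_\gamma$ with $\psi_\gamma$ real.
The map $u\mapsto e^{it\psi_\gamma}\gamma^*u$ preserves the metric and the connection, so $K^t$ is projectively invariant.
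We also have $c_1(K^t)=t\,c_1(K)$ and $K\otimes(K^t)^{-1}\cong K^{1-t}$.

The real $1$-form $\eta=T(d\theta)$ is bounded, and $\theta-\eta=d\psi$ for a smooth real function $\psi$.
For $u,v\in H(K^{1/2+\eps})$ we define the $(2,0)$-form
\[
[u,v]=e^{2i\eps\psi}\,uv\,\tau .
\]

\begin{lemma}\label{lprod}
The form $\omega=[u,v]$ is integrable and square-integrable, with $|\omega|=|u||v|$ and $d\omega=-2i\eps\,\eta\wedge\omega$.
For every $\alpha\in H(K)$ we have
\[
\langle\omega,\alpha\rangle=2i\eps\int_Y\eta\wedge\omega\wedge T\overline\alpha .
\]
\end{lemma}

\begin{proof}
Clearly $|\omega|=|u||v|$.
Both $u$ and $v$ are bounded and square-integrable, so $\omega$ is integrable and square-integrable.
The wedge product of a $(1,0)$-form with $\omega$ is zero.
Hence \eqref{ehol} gives
\[
d\omega=\bigl(2i\eps\,d\psi-i(1+2\eps)\theta+i\theta\bigr)\wedge\omega=-2i\eps\,\eta\wedge\omega .
\]
The forms $\eta$, $\alpha$ and $T\overline\alpha$ are bounded.
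So $\omega\wedge T\overline\alpha$ and its differential $d\omega\wedge T\overline\alpha+\omega\wedge\overline\alpha$ are integrable.
By Gaffney's formula,
\[
\langle\omega,\alpha\rangle=\int_Y\omega\wedge\overline\alpha=-\int_Yd\omega\wedge T\overline\alpha ,
\]
which is the stated identity.
\end{proof}

\subsection{The dimension near weight one half}

The next proposition is the main step.
Example \ref{ebidisc} shows that its second part fails for a product of curves.

\begin{proposition}\label{pdim}
\begin{enumerate}[label=(\roman*)]
\item We have $d(K^{1/2})=0$.
\item If $X$ is K\"ahler, then $d(K^{1/2+\eps})=o(\eps^2)$ as $\eps\to0$, for both signs of $\eps$.
\end{enumerate}
\end{proposition}

\begin{proof}
For (i), let $u\in H(K^{1/2})$.
By Lemma \ref{lprod} with $\eps=0$, the form $[u,u]$ belongs to $H(K)$ and is orthogonal to $H(K)$.
So $|u|^2=|[u,u]|=0$.

For (ii), fix $\delta>0$ and take $T',T''$ from Lemma \ref{lsplit}.
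Choose a constant $C_1$, depending only on $\|\eta\|_\infty$, such that
\[
|\eta\wedge\omega|\leq C_1|\omega|,\qquad|\eta\wedge\omega\wedge a|\leq C_1|\omega||a|
\]
for all $(2,0)$-forms $\omega$ and all $1$-forms $a$.
Write $H=H(K^{1/2+\eps})$, and let $B$ be its Bergman function.
We may assume $H\neq0$.

Let $u\in H$ be a unit vector.
Choose orthonormal bases $(u_j)$ of $H$ and $(\alpha_k)$ of $H(K)$, and put $\omega_j=[u,u_j]$.
We want to estimate the finite number
\[
\Lambda=\int_YB|u|^2d\mu=\sum_j\|\omega_j\|^2 .
\]
By Lemma \ref{lprod} we have $\langle\omega_j,\alpha_k\rangle=2i\eps\,(b_{jk}'+b_{jk}'')$, where
\[
b_{jk}'=\int_Y\eta\wedge\omega_j\wedge T'\overline{\alpha_k},\qquad
b_{jk}''=\int_Y\eta\wedge\omega_j\wedge T''\overline{\alpha_k}.
\]
We estimate the first matrix by rows and the second by columns.

For fixed $j$, the antilinear functional $\alpha\mapsto\int_Y\eta\wedge\omega_j\wedge T'\overline\alpha$ on $H(K)$ has norm at most $C_1C_\delta\|\omega_j\|$.
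Summing first over $k$ and then over $j$, we get
\begin{equation}\label{enear}
\sum_{j,k}|b_{jk}'|^2\leq C_1^2C_\delta^2\,\Lambda .
\end{equation}

For fixed $k$, the linear functional $v\mapsto\int_Y\eta\wedge[u,v]\wedge T''\overline{\alpha_k}$ on $H$ has squared norm at most $C_1^2\int_Y|u|^2|T''\overline{\alpha_k}|^2d\mu$, by the Cauchy--Schwarz inequality.
This bounds $\sum_j|b_{jk}''|^2$.
For each $y\in Y$, the antilinear map $\alpha\mapsto T''\overline\alpha(y)$ has norm at most $\delta$ and takes values in a space of complex dimension $4$.
Hence $\sum_k|T''\overline{\alpha_k}(y)|^2\leq4\delta^2$.
As $\|u\|=1$, we obtain
\begin{equation}\label{efar}
\sum_{j,k}|b_{jk}''|^2\leq4C_1^2\delta^2 .
\end{equation}

From \eqref{enear} and \eqref{efar} it follows that
\[
\sum_j\|\Pi\omega_j\|^2=\sum_{j,k}|\langle\omega_j,\alpha_k\rangle|^2\leq8C_1^2\eps^2\bigl(C_\delta^2\Lambda+4\delta^2\bigr).
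\]
On the other hand, Lemmas \ref{lgap} and \ref{lprod} give $\|\omega_j-\Pi\omega_j\|\leq2C_0C_1|\eps|\,\|\omega_j\|$.
Adding the two orthogonal components yields
\[
\Lambda\leq\bigl(8C_\delta^2+4C_0^2\bigr)C_1^2\eps^2\,\Lambda+32\,C_1^2\delta^2\eps^2 .
\]
None of the constants depends on $\eps$ or $u$.
So there is $\eps_\delta>0$ such that $\Lambda\leq64\,C_1^2\delta^2\eps^2$ for all $|\eps|\leq\eps_\delta$ and all unit vectors $u\in H$.
By Lemma \ref{ltoep},
\[
d(K^{1/2+\eps})\leq64\,C_1^2\,\mu(\F)\,\delta^2\eps^2\qquad\text{for }|\eps|\leq\eps_\delta .
\]
Since $\delta$ is arbitrary and $C_1$ is independent of $\delta$, this proves (ii).
\end{proof}

\subsection{The proof of Main Theorem II}

\begin{proof}[Proof of Theorem \ref{tmain2}]
We first show that $X$ is of general type.
By the Enriques--Kodaira classification, as worked out in \cite[Section 2]{ADL}, an aspherical compact complex surface is minimal and belongs to one of the following classes:
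\begin{enumerate}[label=(\alph*)]
\item surfaces of class VII with $\sigma=-b_2<0$;
\item Inoue--Bombieri surfaces, whose fundamental groups are solvable;
\item surfaces finitely covered by a torus or by a bundle of elliptic curves over a curve of positive genus, whose fundamental groups contain $\Z^2$;
\item surfaces of general type.
\end{enumerate}
Proposition \ref{pdim}(i) and Corollary \ref{cindex} give $\sigma(X)=8h^1(K^{1/2})\geq0$, which excludes (a).
A solvable hyperbolic group is virtually cyclic, so it is not the fundamental group of a closed aspherical $4$-manifold.
This excludes (b).
A hyperbolic group does not contain $\Z^2$, which excludes (c).

Thus $X$ is a minimal surface of general type.
In particular it is projective and $K_X^2>0$.
We apply Corollary \ref{cindex} to $L=K^{1/2+\eps}$ and use Proposition \ref{pdim}(ii):
\[
\frac{\sigma(X)}{8}\geq\frac{\eps^2}{2}K_X^2-d(K^{1/2+\eps})-d(K^{1/2-\eps})=\frac{\eps^2}{2}K_X^2-o(\eps^2).
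\]
The right side is positive for small $\eps\neq0$.
Hence $\sigma(X)>0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cneg}]
Asphericity, the fundamental group and the absolute value of the signature are homotopy invariants.
So the first statement follows from Theorem \ref{tmain2}.
A closed manifold of negative sectional curvature is aspherical and has a word-hyperbolic fundamental group, which gives the second.
\end{proof}

\begin{remark}
The only compact quotients of bounded domains with $K_X^2=8\chi$ that we know are quotients of the bidisc.
By Theorem \ref{tmain2}, any other aspherical example would have a non-hyperbolic fundamental group.
We do not know whether another example exists.
\end{remark}

\end{document}
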